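\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\U}{\mathbb U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Static metrics and mass minimization]{Static metrics and mass minimization for ALH manifolds with deformed conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mass minimizers among asymptotically locally hyperbolic (ALH) manifolds are known to be static. We prove a global converse in dimensions $3\le n\le5$. A complete static ALH manifold with negative sectional curvature and a strictly convex potential has less mass than any other complete manifold with the same asymptotics and $R\ge-n(n-1)$. This gives the sharp positive mass theorem, with rigidity, for every conformal infinity near the round sphere. For $n=3,4$ we also prove a sharp Penrose inequality whose extremals include static black holes with no spatial symmetry.
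\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

Fix a closed connected Riemannian manifold $(N,\gamma)$ of dimension $n-1\ge2$. A \emph{static background} with conformal infinity $(N,\gamma)$ is a complete connected $n$-manifold $(M_0,b)$ with one end, together with a function $V_0$ solving
\[
\nabla^2V_0=V_0(\Ric_b+nb),\qquad \Delta V_0=nV_0 .
\]
We require that the end is compactified by $N$ with defining function $1/V_0$, and that $V_0^{-2}b$ extends to a $C^2$ metric inducing $\gamma$. We consider two kinds of backgrounds:
\begin{itemize}
\item \emph{Solitons}: $M_0$ has no boundary and $V_0>0$.
\item \emph{Black holes}: $M_0\cong[0,\infty)\times N$, and $V_0$ is positive except on $\partial M_0$, where it vanishes. Then $|\nabla V_0|$ is a constant $\kappa>0$ on $\partial M_0$.
\end{itemize}
We call the background \emph{nonpositively curved} if $\sec_b\le0$ and $\Ric_b+nb\ge0$, and \emph{negatively curved} if both inequalities are strict. The second inequality says that $V_0$ is convex. When $n=3$ the two are equivalent.

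Put $r=V_0$ and fix $q\in(\frac n2,n)$. A complete connected manifold $(M,g)$ is \emph{ALH with respect to the background} if it has one end, identified with the end of $M_0$, on which $e=g-b$ and all its covariant derivatives are $O(r^{-q})$ and $r(R_g+n(n-1))$ is integrable. Its Wang--Chru\'sciel--Herzlich mass \cite{W,CH} is
\begin{equation}\label{mass}
m(g,V_0)=\lim_{s\to\infty}\int_{\{r=s\}}\big[V_0(\Div e-d\tr e)(\nu)+(\tr e)\,\nu(V_0)-e(\nabla V_0,\nu)\big]\,d\sigma_b .
\end{equation}

\vspace{4pt}
\noindent{\bf Convention:} Normals $\nu$ point toward infinity, and the mean curvature is $H=\Div\nu$.
\vspace{4pt}

L.-H. Huang and H. C. Jang \cite{HJ} proved that an ALH manifold which minimizes the mass is static, and deduced the rigidity of several positive mass theorems. Their result raises the converse question: when does a static metric minimize the mass among \emph{all} competitors with $R_g\ge-n(n-1)$?

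The answer is known for hyperbolic space \cite{W,CH,ACG,CD,HJM}, for the toroidal cusp \cite{CGNP,HJ}, and for the Horowitz--Myers soliton, by the theorem of S.~Brendle and P.-K.~Hung \cite{BH}. Penrose inequalities modeled on Kottler metrics appear in \cite{LN,OAI}. In all these results the conformal infinity has constant curvature and the extremal metric is explicit.

M.~Anderson, P.~Chru\'sciel and E.~Delay \cite{ACD} constructed infinite-dimensional families of static backgrounds by deforming the conformal infinity. These are not explicit. They are the natural candidates for the ground states of gravity with the given boundary metric, and for $n=3$ their holographic energy is nonpositive \cite{HW}. Spinor methods give lower energy bounds for curved boundaries \cite{CS}, but equality in those requires a Killing spinor. We know of no earlier sharp bound for a generic conformal infinity.

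\begin{Theorem}\label{T1}
Let $3\le n\le5$ and let $(M_0,b,V_0)$ be a nonpositively curved soliton. Let $(M,g)$ be ALH with respect to it, without boundary, and with $R_g\ge-n(n-1)$. Suppose that the identification of the ends extends to a continuous map $M\to M_0$. Then:
\begin{enumerate}
\item $m(g,V_0)\ge0$, and equality forces $(M,g)$ to be static.
\item If the soliton is negatively curved, the continuous extension always exists, and $m(g,V_0)=0$ only if $(M,g)$ is isometric to $(M_0,b)$.
\end{enumerate}
\end{Theorem}

The competitor $g$ need not be close to $b$ on any compact set. Negative curvature is an open condition, so Example~\ref{ex1} gives the following consequence.

\begin{Corollary}\label{C2}
Let $3\le n\le5$. Every smooth metric $\gamma$ on $S^{n-1}$ that is $C^{2,\alpha}$-close to the round metric is the conformal infinity of a soliton $(M_0,b,V_0)$ with the following property. Among all boundaryless manifolds, of any topology, that are ALH with respect to it and satisfy $R_g\ge-n(n-1)$, it is the unique minimizer of the mass.
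\end{Corollary}

For a manifold $M$ with boundary, let $\mathcal A(M,g)$ be the infimum of the areas of hypersurfaces enclosing $\partial M$. It equals $|\partial M|$ when $\partial M$ is outer-minimizing.

\begin{Theorem}\label{T3}
Let $n=3$ or $4$ and let $(M_0,b,V_0)$ be a nonpositively curved black hole. Let $(M,g)$ be ALH with respect to it, with $R_g\ge-n(n-1)$ and with compact nonempty boundary on which $H\le0$. Suppose that the projection of the end onto $N$ extends to a continuous map $M\to N$. Then
\[
m(g,V_0)\ge2\kappa\big(\mathcal A(M,g)-|\partial M_0|\big).
\]
The background attains equality.
\end{Theorem}

In particular, the background minimizes the mass among competitors whose horizon is at least as large. For $n=3$ and any $\kappa>0$, the theorem applies to every $\gamma$ sufficiently near a hyperbolic metric on a closed surface (Example~\ref{ex2}).

Both theorems follow from a volume comparison in dimension $d=n+1$. Let $(P_0,h)$ be a $C^2$ conformally compact $d$-manifold with one end and $\Ric_h=-(d-1)h$. Let $r$ be comparable to the reciprocal of a defining function, as in Section~\ref{lifts}. We call a complete boundaryless manifold $(P,g)$ \emph{asymptotic} to $(P_0,h)$ if two conditions hold:
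\begin{itemize}
\item Its only end is identified with that of $P_0$, and $k=g-h$ and its derivatives are $O(r^{-q})$ with $q>\frac{d-1}2$.
\item This identification extends to a continuous map $f:P\to P_0$, which we may take to be smooth.
\end{itemize}
Put $\U(k)=\Div_hk-d\tr_hk$, $\ \rho_g=\max\{-R_g,0\}/(d(d-1))$, and
\[
\M(s)=\int_{\{r=s\}}\U(k)(\nu)\,d\sigma_h+2(d-1)\big(\Vol_g\{r\le s\}-\Vol_h\{r\le s\}\big),
\]
where $\{r\le s\}$ is the compact region bounded by $\{r=s\}$. The limit of $\M(s)$ is the volume-renormalized mass of M.~Dahl, K.~Kr\"oncke and S.~McCormick \cite{DKM}.

\begin{Theorem}\label{T4}
Let $3\le d\le6$ and $\sec_h\le0$. If $(P,g)$ is asymptotic to $(P_0,h)$ and $R_g\ge-d(d-1)$ outside a compact set $K$, then
\[
\liminf_{s\to\infty}\M(s)+2(d-1)\int_K\big(\rho_g^{d/2}-1\big)\,d\mu_g\ge0 .
\]
\end{Theorem}

This is a noncompact relative of Schoen's volume conjecture. Earlier results treat metrics near $h$ \cite{HJS,DKM}, or $d=3$ with $h$ hyperbolic space \cite{BC,DKM,McC}.

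We prove Theorem~\ref{T4} by deforming $f$ to a map with almost no volume expansion, a strategy familiar from Besson--Courtois--Gallot \cite{BCG}. Our map minimizes a smoothing of $\int\sum_i\mu_i$, where $\mu_i$ are the singular values of its differential. The Bochner formula for this energy involves the \emph{scalar} curvature of the domain, whereas the formula of Eells--Sampson \cite{ES} involves the Ricci curvature. The underlying identity for orthonormal frames is of the type used by J.~Nester \cite{Ne}. A penalty term plays the role of the capillarity term of Schoen--Yau \cite{SY}.

The bound $d\le6$ is used only in Appendix~\ref{app}. The bound $n\le4$ in Theorem~\ref{T3} comes from free boundary regularity. We do not treat higher dimensions, backgrounds with some positive curvature, or the equality case of Theorem~\ref{T3}.

\section{Preliminaries}

\subsection{Static backgrounds and their Einstein lifts}\label{lifts}

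The \emph{lift} of a background is the manifold $P_0=(\mathbb R/\ell\mathbb Z)\times M_0$ with metric $h=V_0^2d\theta^2+b$. For a soliton the period $\ell$ is arbitrary. For a black hole we take $\ell=2\pi/\kappa$ and collapse the circles over $\partial M_0$, which gives a smooth metric on $\mathbb R^2\times N$. In both cases $h$ is conformally compact and $\Ric_h=-nh$.

Let $Y,Y'$ be orthonormal and tangent to $M_0$. The plane spanned by $\cos a\,\partial_\theta/V_0+\sin a\,Y$ and $Y'$ has curvature
\[
-\cos^2a\,(\Ric_b+nb)(Y',Y')+\sin^2a\,\sec_b(Y,Y').
\]
So the background is nonpositively (negatively) curved exactly when $h$ is.

A conformally compact Einstein manifold has bounded geometry: the injectivity radius is bounded below, and the curvature and all its derivatives are bounded. We choose $r$ so that, on the end, $t=\log r$ has bounded derivatives of all orders and $|\nabla t|$ is bounded below. On a lift we take $r=V_0$. The function $t$ differs from the distance to a fixed point by a bounded amount, and $\Vol_h\{r\le s\}=O(s^{d-1})$.

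\begin{example}[Deformations of hyperbolic space]\label{ex1}
By \cite[Theorem A]{Lee}, if a smoothly conformally compact Einstein metric has nonpositive curvature, then every boundary metric $C^{2,\alpha}$-close to its own is the conformal infinity of a nearby $C^{2,\alpha}$ conformally compact Einstein metric. For the boundary metrics $d\theta^2+\gamma$, the solution inherits the $O(2)$ symmetry in $\theta$, so it is the lift of a static background \cite{ACD}. Its curvature is uniformly close to that of the original metric. Starting from hyperbolic space, we obtain a negatively curved soliton for each $\gamma$ near the round metric.
\end{example}

\begin{example}[Deformations of Kottler metrics]\label{ex2}
Let $\gamma$ be hyperbolic, $V_0^2=\varrho^2-1-2m\varrho^{2-n}$, and $b=V_0^{-2}d\varrho^2+\varrho^2\gamma$. The curvature operator of the lift is diagonal, with entries
\[
-1+(n-1)(n-2)m\varrho^{-n},\qquad-1-(n-2)m\varrho^{-n},\qquad-1+2m\varrho^{-n}.
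\]
For $n=3$ these are negative for every black hole in the family, and $\kappa$ takes all positive values. For $n=4$ they are negative when the horizon radius satisfies $\frac12<\varrho^2<\frac32$. As in Example~\ref{ex1}, each of these black holes deforms, with $\kappa$ fixed, to a negatively curved black hole for every nearby $\gamma$.
\end{example}

\subsection{The mass of a lift}

Let $(M,g)$ be ALH and boundaryless. The operator $\Delta_g-n$ is an isomorphism between the weighted H\"older spaces of decay rate $s$, for $-1<s<n$ \cite{GL,Lee}. So there is a solution of $\Delta_gV=nV$ such that $V-V_0$ and its derivatives are $O(r^{1-q})$. It is positive by the maximum principle. The metric
\begin{equation}\label{lift}
\hat g=V^2d\theta^2+g\quad\text{satisfies}\quad R_{\hat g}=R_g-2n\ge-d(d-1)\quad\text{wherever }R_g\ge-n(n-1).
\end{equation}

\begin{lemma}\label{L:mass}
For a soliton background, $\hat g$ has $\lim\M(s)=\ell\,m(g,V_0)$. For a black hole background, suppose instead that $V$ solves $\Delta_gV=nV$ on an exterior domain $\Omega$, with the same asymptotics and with $V=0$, $|\nabla V|=\kappa$ on $\partial\Omega$. Then
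\[
\lim\M(s)=\ell\big[m(g,V_0)-2\kappa(|\partial\Omega|-|\partial M_0|)\big].
\]
\end{lemma}
\begin{proof}
Quadratic terms contribute $O(s^{n-2q})\to0$, so we discard them. Then $k=e+2V_0(V-V_0)d\theta^2$, and the boundary term in $\M(s)$ equals
\[
\ell\int_{\{r=s\}}\big[V_0(\Div e-d\tr e)(\nu)+e(\nabla V_0,\nu)-2\nu(V-V_0)\big]\,d\sigma_b .
\]
Since $nV=\Delta_gV$ and $nV_0=\Delta_bV_0$, the divergence theorem shows that the volume term equals
\[
2\ell\int_{\{r=s\}}\big[\nu(V-V_0)-e(\nabla V_0,\nu)+\tfrac12(\tr e)\nu(V_0)\big]\,d\sigma_b-2\ell\kappa(|\partial\Omega|-|\partial M_0|).
\]
The last term is absent for solitons. Add the two expressions and compare with \eqref{mass}.
\end{proof}

\subsection{A divergence identity for maps}

Let $F:(P,g)\to(P_0,h)$ be a smooth map between $d$-manifolds and let $\delta\in(0,1]$. Define
\[
G=\delta^{-1}dF,\quad W=(1+G^*G)^{1/2},\quad X=GW^{-1},\quad T=G(1+W)^{-1},\quad y=\log\det(1+W).
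\]
At a point, choose orthonormal bases with $dF(e_i)=\mu_if_i$ and $\mu_1\ge\dots\ge\mu_d\ge0$. The singular values of $W$, $W^{-1}$, $X$, $T$ are, respectively,
\[
w_i=(1+\mu_i^2/\delta^2)^{1/2},\qquad c_i=1/w_i,\qquad x_i=\mu_ic_i/\delta,\qquad\tau_i=x_i/(1+c_i).
\]
Put $J=\prod\mu_i$, $\ \bar\mu_i=x_i\mu_i$ and $\hat c=\max c_i$. A subscript $*$ denotes the value of a quantity when all $\mu_i=1$. We have $\mu_i-\delta\le\tau_i\mu_i\le\bar\mu_i\le\mu_i$ and
\begin{equation}\label{yJ}
e^{y-y_*}\le\prod_i(\mu_i+2\delta),\qquad\log J\le\frac{y-y_*}{1-c_*}.
\end{equation}
The second inequality holds because $\log\mu$ is a strictly concave function of $\log(1+w)$, with slope $1/(1-c)$. It is an equality only if all $\mu_i=1$.

The tensor $T$ is the gradient of $E(G)=\tr W-\log\det(1+W)$. The Hessian of $E$ is positive definite, since its eigenvalues are derivatives and difference quotients of the odd increasing function $\lambda\mapsto\lambda/(1+\sqrt{1+\lambda^2})$. Finally, set
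\[
k_{ij}=-\sec_h(f_i,f_j),\qquad\K=\sum_{i\ne j}\big[(1-c_ic_j)\sec_g(e_i,e_j)+k_{ij}\bar\mu_i\bar\mu_j\big].
\]

\begin{proposition}\label{P:id}
Let $d\le6$ and $\Psi=\Div T$. At each point there are a number $Q\ge(\min c_i)^4|\nabla G|^2$ and a vector $D$ such that
\begin{gather}
2\Div(W^{-1}\nabla y)=Q-|D|^2-|W^{-1}\nabla y|^2+|\Psi|^2+\K+2\ip X{\nabla\Psi},\label{id}\\
|D|^2\le\tfrac{19}{20}Q+C(|\Psi|^2+|\nabla y|^2),\label{D1}\\
|D|+|\Div W^{-1}|\le C\hat c\,(\sqrt Q+|\nabla y|).\label{D2}
\end{gather}
The constant $C$ is universal.
\end{proposition}

The proof is in Appendix~\ref{app}. We use the proposition mostly in the following form.

\begin{corollary}\label{C:max}
Let $B$ be a smooth function. At a local maximum of $y-B$,
\begin{equation}\label{max1}
\K+2\ip X{\nabla\Psi}\le C\big(|\Psi|^2+|\nabla B|^2+|\nabla^2B|\big).
\end{equation}
If $\hat c$ is smaller than a universal constant at that point, then
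\begin{equation}\label{max2}
\K+2\ip X{\nabla\Psi}\le C\hat c\,\big(|\nabla B|^2+|\nabla^2B|\big).
\end{equation}
\end{corollary}
\begin{proof}
At the point, $\nabla y=\nabla B$ and $\nabla^2y\le\nabla^2B$. By \eqref{D2},
\[
\Div(W^{-1}\nabla y)\le C\hat c\,\big(|\nabla^2B|+|\nabla B|^2+\sqrt Q\,|\nabla B|\big).
\]
Insert this in \eqref{id}. Estimate $|D|^2$ by \eqref{D1} for the first claim and by \eqref{D2} for the second. The remaining multiple of $Q$ absorbs the term containing $\sqrt Q$.
\end{proof}

\section{Construct a comparison map}

In this section $P$ and $P_0$ are complete manifolds of bounded geometry and of dimension $d\le6$, and $\sec_h\le0$. The map $f:P\to P_0$ has $df$ bounded and $\nabla^jdf\in L^2\cap L^\infty$ for all $j\ge1$. These conditions hold in the setting of Theorem~\ref{T4}.

For a section $\xi$ of $f^*TP_0$, let $F=\exp_f\xi$ and $u=|\xi|$, and let $\xi_1$ be the final velocity of the geodesic $s\mapsto\exp_f(s\xi)$, $0\le s\le1$. We study the equation
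\begin{equation}\label{eq}
\Div T=\epsilon\,\xi_1 .
\end{equation}
It is the Euler--Lagrange equation of the density $\delta E(G)+\frac\epsilon2u^2$. Write $H^\infty=\bigcap_jH^j$ for the unweighted Sobolev spaces.

\begin{proposition}\label{P:ex}
For $\delta,\epsilon\in(0,1]$, equation \eqref{eq} has a solution $\xi\in H^\infty$. It can be chosen invariant under any compact group of isometries for which $f$ is equivariant. Moreover:
\begin{enumerate}
\item With $C$ independent of $\delta$ and $\epsilon$, we have $\epsilon u\le C$ and $\sup u\le C\big(1+\sup_p\int_{B_1(p)}u\big)$.
\item For fixed $\delta$, a family of solutions with $\sup u$, $\sup|dF|$ and $\|u\|_{L^2}$ bounded is bounded in every $H^j$.
\end{enumerate}
\end{proposition}

We first record a Liouville theorem.

\begin{lemma}\label{L:liou}
A smooth map $F:\mathbb R^d\to\mathbb R^d$ with $dF$ bounded and $\Div T=0$ is affine.
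\end{lemma}
\begin{proof}
The matrix $W^{-1}$ is uniformly positive. By \eqref{id} and \eqref{D1}, for large $\Lambda$ the bounded function $z=\sup e^{\Lambda y}-e^{\Lambda y}$ satisfies
\[
-\Div(W^{-1}\nabla z)\ge c|\nabla^2F|^2,\qquad\inf z=0 .
\]
By the weak Harnack inequality, the mean of $z^2$ over $B_{2R}$ tends to zero as $R\to\infty$. Let $\zeta$ be a standard cutoff between $B_R$ and $B_{2R}$, and let $a>0$. Testing with $\zeta^2/(z+a)$ gives $\int\zeta^2|\nabla z|^2(z+a)^{-2}\le CR^{d-2}$. Now test with $\zeta^2$, apply Cauchy--Schwarz, and let $a\to0$. This gives
\[
R^{2-d}\int_{B_R}|\nabla^2F|^2\le C\Big(R^{-d}\int_{B_{2R}}z^2\Big)^{1/2}\longrightarrow0 .
\]
The function $dF$ solves the differentiated system $\Div(E''(G)\nabla dF)=0$. Its coefficients are uniformly positive and uniformly continuous functions of $dF$. For such systems, once the scaled energy on $B_R$ is small, the scaled energy on $B_\varrho$ is at most $C\varrho/R$ (Giusti--Miranda; see \cite[Chapter IV]{Gi}). Letting $R\to\infty$ gives $\nabla^2F=0$.
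\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ex}]
Jacobi field comparison gives
\begin{equation}\label{jac}
\nabla\xi_1=H_1\circ dF-L\circ df,\qquad\nabla\xi=L^*\circ dF-H_0\circ df .
\end{equation}
Here $H_0,H_1\ge1$ are the Hessians of half the squared distance in the universal cover, at the two ends of the geodesic, and $\|L\|\le1$. Writing $\|df\|$ for the operator norm, we obtain
\begin{equation}\label{pen}
\ip X{\nabla\xi_1}\ge\sum_ix_i(\mu_i-\|df\|),\qquad\ip T{\nabla\xi_1}\ge\sum_i\mu_i-C\ge|\nabla u|-C .
\end{equation}
Steps 1--3 estimate a given solution $\xi\in H^\infty$.

\medskip\noindent{\bf Step 1: the bound on $u$.}
Let $\varrho$ be the distance to a point $p$, and let $A$ exceed the rate of volume growth of $P$. Put $v=e^{-A\varrho}(1+u)$. For $j\ge0$, pair \eqref{eq} with $\zeta\xi_1$, where $\zeta=v^{j+1}/(1+u)$.

We have $du(e_i)=\mu_i\ip{f_i}{\xi_1}/u+O(1)$, so $\ip{T\nabla u}{\xi_1}\ge-Cu$. Together with \eqref{pen} and $\|T\|\le1$, this yields
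\[
\int\zeta\,(|\nabla u|+\epsilon u^2)\le C(j+1)\int v^{j+1}.
\]
Hence $\|v^{j+1}\|_{W^{1,1}}\le C(j+1)^2\int v^{j+1}$. Moser iteration with the embedding $W^{1,1}\subset L^{d/(d-1)}$ gives $u(p)\le C\int v$. The case $j=0$ and Cauchy--Schwarz give $\int v\le C/\epsilon$. This proves (1).

\medskip\noindent{\bf Step 2: the bound on $dF$.}
Since $\xi$ and $\nabla\xi$ vanish at infinity, either $\sup y$ is at most the corresponding supremum for $f$, or it is attained. At a maximum, \eqref{max1}, \eqref{pen} and $\K\ge-C$ give $\epsilon\mu_1\le C$. So $y$, and therefore $dF$, is bounded on $P$ in terms of $\delta$ and $\epsilon$.

\medskip\noindent{\bf Step 3: higher derivatives.}
Suppose that $u$ and $dF$ are bounded along a sequence of solutions while $\sup|\nabla dF|\to\infty$. Rescale the domain and the target by this supremum, around points where it is nearly attained. By the Schauder estimates for strongly elliptic systems, a subsequence converges in $C^2_{\rm loc}$ to a map that contradicts Lemma~\ref{L:liou}. So $\nabla dF$ is bounded, and then so are all higher derivatives.

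Let $\mathcal E(\xi)$ be the Euler--Lagrange operator written in the variable $\xi$. The density is strictly convex in $\nabla\xi$. So
\[
\Big(\int_0^1D\mathcal E(s\xi)\,ds\Big)\xi=-\mathcal E(0)
\]
is a uniformly strongly elliptic linear system for $\xi$, whose coefficients have bounded derivatives. Since $\mathcal E(0)\in H^\infty$, summing interior estimates over unit balls proves (2).

\medskip\noindent{\bf Step 4: existence.}
Along a geodesic homotopy with velocity $\eta$, the second derivative of the density is at least
\begin{equation}\label{second}
\delta^{-1}E''(\nabla\eta,\nabla\eta)+\epsilon|\eta|^2,
\end{equation}
because the curvature term $-\sum\tau_i\mu_i\ip{R(\eta,f_i)f_i}\eta$ is nonnegative. Applying this to $s\mapsto\int\ip{\mathcal E(s\xi)}\xi$ gives $\epsilon\|\xi\|_{L^2}\le\|\mathcal E(0)\|_{L^2}$. By \eqref{second}, the linearization at a solution is coercive on $H^1$, so it is an isomorphism $H^{j+2}\to H^j$.

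Replace $f$ in the equation by $f_s=\exp_f(-s\epsilon^{-1}\Div T_f)$, $0\le s\le1$, where $T_f$ is the tensor $T$ of the map $f$. These maps satisfy our hypotheses uniformly in $s$. For $s=1$ the map $F=f$ is a solution. The set of $s$ for which a solution exists is open by the implicit function theorem and closed by the estimates above. Hence it contains $0$. The whole argument can be carried out on invariant sections.
\end{proof}

\section{Bound the Jacobian and compare volumes}

In this section we prove Theorem~\ref{T4}. Because the volume is infinite, a bound $J\le1+o(1)$ is not enough; the error must be integrable. The first lemma shows that no error arises where both metrics are Einstein.

\begin{lemma}\label{L:conv}
Let $d\ge3$. Suppose that $\Ric_g=-(d-1)g$ at a point, that $\Ric_h=-(d-1)h$ and $\sec_h\le0$, and that both curvature tensors are bounded by $\Lambda$. Assume either that $\epsilon>0$, or that $\epsilon=0$ and $\sec_h\le-1/\Lambda$. If $\delta$ is small in terms of $\Lambda$ and $\epsilon$, all $\mu_i$ lie in $[1/\Lambda,\Lambda]$, and $y\ge y_*$, then
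\[
\Phi:=\K+2\epsilon\sum_ix_i(\mu_i-1)\ge y-y_* .
\]
\end{lemma}
\begin{proof}
Freeze the sectional curvatures and regard $\Phi$ and $y$ as functions of $v_i=\log\mu_i$. The symmetric matrices $k_{ij}$ and $-\sec_g(e_i,e_j)$ both have row sums $d-1$, and $x_*^2+c_*^2=1$. So $\Phi(0)=0$, and all first partial derivatives of $\Phi$ at $0$ are equal. Hence $\Phi-a(y-y_*)$ vanishes to second order at $0$ for a suitable number $a$.

As $\delta\to0$, we have $a\to2(d-1)+2\epsilon$ and, in $C^2$ on the box $|v_i|\le\log\Lambda$,
\[
y-y_*\to\sum v_i,\qquad\Phi\to\sum_{i\ne j}k_{ij}(e^{v_i+v_j}-1)+2\epsilon\sum(e^{v_i}-1).
\]
The last function is uniformly convex under either hypothesis. So for small $\delta$ the function $\Phi-a(y-y_*)$ is convex on the box, hence nonnegative, and $a\ge1$.
\end{proof}

The second lemma measures the volume that $F$ moves across large spheres. Fix $A>d-1$ and a smooth, positive, nonincreasing function $\phi$ with $\phi(t)=1$ for $t\le0$ and $\phi(t)=e^{-At}$ for $t\ge1$. On $P_0$ define
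\[
\phi_j=\phi(t-j),\qquad\chi_j=\phi_j-\frac{\tau'}a\Delta\phi_j,\qquad\text{where }\tau'=\frac{d\tau}{d\mu}\Big|_{\mu=1},\quad a=(d-1)(\tau_*+\tau')+\epsilon .
\]
Since $\tau'=O(\delta)$, we have $\frac12\phi_j\le\chi_j\le2\phi_j$ for small $\delta$.

\begin{lemma}\label{L:flux}
Let $(P,g)$ be asymptotic to $(P_0,h)$, and suppose that $\M(s)$ has a limit $\M$. Let $\xi\in H^\infty$ solve \eqref{eq} with $\delta$ small. Assume that $\epsilon=0$ or that $k$ vanishes near infinity. Then
\[
\limsup_{j\to\infty}\int_P(\chi_j\circ F)(1-J)\,d\mu_g\le\frac{\M}{2(d-1)} .
\]
\end{lemma}
\begin{proof}
The map $F$ is properly homotopic to $f$, which has degree one modulo $2$. So $F$ is onto, and the area formula gives $\int_P(\chi_j\circ F)J\ge\int_{P_0}\chi_j$. It suffices to show that
\begin{equation}\label{flux}
\int_P\chi_j\circ F\,d\mu_g-\int_{P_0}\chi_j\,d\mu_h\longrightarrow\frac{\M}{2(d-1)}.
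\end{equation}

On the end, terms quadratic in $k$, $\xi$ and their derivatives are integrable, so they contribute $o(1)$ below. For the identity map from $h+k$ to $h$, we have $T=\tau_*+\frac12(\tau_*-\tau')k$ to first order. The linear part of $\Div T$ is therefore
\[
\mathsf Lk=-\tfrac12(\tau_*+\tau')\,\U(k)-\tfrac12\tau'\,d\tr k .
\]
By naturality, the linear part of \eqref{eq} reads $\mathsf L(k-\mathcal L_\xi h)-\epsilon\xi=0$. Pair it with $\nabla\phi_j$ and integrate by parts, using $\Div\nabla^2\phi_j=\nabla\Delta\phi_j-(d-1)\nabla\phi_j$. The result is
\[
a\int\ip\xi{\nabla\chi_j}=-\tfrac12(\tau_*+\tau')\int\ip{\U(k)}{\nabla\phi_j}+\tfrac12\tau'\int\tr k\,\Delta\phi_j+o(1).
\]
By Taylor expansion, the left side of \eqref{flux} equals
\[
\int\ip\xi{\nabla\chi_j}+\Big(\int_P\phi_j\circ f\,d\mu_g-\int_{P_0}\phi_j\,d\mu_h\Big)-\frac{\tau'}{2a}\int\tr k\,\Delta\phi_j+o(1).
\]
The terms containing $\tr k\,\Delta\phi_j$ cancel. The coefficient $(\tau_*+\tau')/2a$ equals $1/(2(d-1))$ if $\epsilon=0$, and in the other case the integral it multiplies vanishes for large $j$. By the coarea formula, what remains is
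\[
\frac1{2(d-1)}\int\M(e^t)\,\big(-\phi'(t-j)\big)\,dt+o(1).
\]
This proves \eqref{flux}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
\noindent{\bf Step 1: a Schwarz lemma.}
Assume first that $g=h$ near infinity, so that $\M(s)$ equals a constant $\M$ for large $s$. Let $\rho\ge\rho_g$ be smooth and positive, with $\rho=1$ near infinity. Choose a compact set $K_1$ outside which $\rho=1$ and $f$ is a local isometry. Let $\psi>0$ be smooth and equal to $r^{-A}$ near infinity. For $\eta\in(0,1)$ put
\[
B=\tfrac d2\log\rho+\eta\psi .
\]

\noindent{\bf Claim:} If $\epsilon$ is small, and $\delta$ is small depending on $\epsilon$, then the solution of \eqref{eq} satisfies $y-y_*\le B$.

\medskip
Suppose not. Since $y-y_*-B\to0$ at infinity, this function has a positive maximum at some point $p$. By \eqref{max1}, \eqref{pen} and Proposition~\ref{P:ex}(1), we have $\epsilon\mu_1\le C$ at $p$. By \eqref{yJ}, $\prod(\mu_i+2\delta)\ge e^{\min B}$ there. So for small $\delta$ all $\mu_i(p)$ lie in a compact subinterval of $(0,\infty)$ that depends on $\epsilon$ but not on $\delta$. In particular $\hat c\le C_\epsilon\delta$, and \eqref{max2} gives
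\begin{equation}\label{atp}
\K+2\epsilon\sum_ix_i(\mu_i-\|df\|)\le C_\epsilon\delta\,\big(|\nabla B|^2+|\nabla^2B|\big)\quad\text{at }p .
\end{equation}

\noindent{\bf Case 1:} $p\in K_1$. The numbers $k_{ij}$ are nonnegative and have row sums $d-1$. The weighted arithmetic-geometric mean inequality gives
\[
\sum_{i\neq j}k_{ij}\mu_i\mu_j\ge d(d-1)J^{2/d}.
\]
As $\delta\to0$ we have $J=e^{y-y_*}+o(1)\ge e^B-o(1)$ and $\K=R_g+\sum k_{ij}\mu_i\mu_j+o(1)$. So \eqref{atp} implies
\[
d(d-1)\,\rho\,\big(e^{2\eta\psi/d}-1\big)\le C\epsilon+o(1).
\]
The left side has a positive lower bound on $K_1$. This is a contradiction if $\epsilon$ and then $\delta$ are small.

\medskip
\noindent{\bf Case 2:} $p\notin K_1$. Here $g$ is Einstein, $\|df\|=1$, and $B=\eta\psi$. Lemma~\ref{L:conv} and \eqref{atp} give $\eta\psi<y-y_*\le C_\epsilon\delta\,\eta\psi$, which is false for small $\delta$. This proves the claim.

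\medskip\noindent{\bf Step 2: integration.}
By the claim and \eqref{yJ}, $J\le\exp(B/(1-c_*))$. Lemma~\ref{L:flux} and dominated convergence give
\[
\frac{\M}{2(d-1)}+\int_P\big(e^{B/(1-c_*)}-1\big)\,d\mu_g\ge0 .
\]
Let $\delta\to0$, then $\eta\to0$, and then let $\rho$ decrease to $\rho_g$. For all large $s$ we obtain
\begin{equation}\label{cpt}
\int_{\{r\le s\}}\rho_g^{d/2}\,d\mu_g\ge\Vol_h\{r\le s\}.
\end{equation}

\noindent{\bf Step 3: cutting off.}
For general $g$ we use a cutoff as in \cite{McC}. Let $k_s=\zeta(r/s)k$, where $\zeta=1$ on $[0,1]$ and $\zeta=0$ near $[2,\infty)$. Let $g_s$ equal $g$ for $r\le s$ and $h+k_s$ for $r\ge s$. On the annulus $\{s\le r\le2s\}$,
\[
R_{g_s}+d(d-1)=\Div\U(k_s)+(d-1)\tr k_s+O(s^{-2q}),
\]
and hence
\[
\rho_{g_s}^{d/2}\,d\mu_{g_s}=\Big(1-\frac{\Div\U(k_s)}{2(d-1)}+O(s^{-2q})\Big)\,d\mu_h .
\]
The annulus has volume $O(s^{d-1})$, so the error term integrates to $o(1)$. Apply \eqref{cpt} to $g_s$ on $\{r\le2s\}$, use the divergence theorem on the annulus, and use $\rho_g\le1$ outside $K$. This gives the theorem.
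\end{proof}

\section{Static solitons are mass minimizers}

We now prove Theorem~\ref{T1}. Let $\hat g$ be the metric \eqref{lift} on $P=(\mathbb R/\ell\mathbb Z)\times M$. It is asymptotic to $h$ through $f(\theta,p)=(\theta,\bar f(p))$, where $\bar f:M\to M_0$ is a smooth extension of the identification of the ends.

\begin{proof}[Proof of Theorem~\ref{T1}(1)]
Theorem~\ref{T4} and Lemma~\ref{L:mass} give $m(g,V_0)\ge0$. Suppose that $m(g,V_0)=0$. Let $g'$ be any metric on $P$ that equals $\hat g$ outside a compact domain $K$. Theorem~\ref{T4}, applied to $g'$, says that
\[
I(g'):=\int_K\rho_{g'}^{d/2}\,d\mu_{g'}\ge\Vol_{\hat g}(K).
\]
Taking $g'=\hat g$ shows that $\rho_{\hat g}=1$ on $K$ and that $\hat g$ minimizes $I$. The first variation of $I$ in a direction $k'$ supported in the interior of $K$ is
\[
\frac1{2(d-1)}\int\ip{\Ric_{\hat g}+(d-1)\hat g}{k'}\,d\mu_{\hat g}.
\]
Since $K$ is arbitrary, $\hat g$ is Einstein. Equivalently, $g$ is static with potential $V$.
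\end{proof}

For rigidity we need the Schwarz lemma with no error at all, so we must remove the penalty term. Its role was to control $\mu_1$ where $dF$ has rank close to one. We show that the circle direction can take over this role.

Assume from now on that the soliton is negatively curved. Then $V_0$ is proper and strictly convex, so $M_0$ is contractible and $\bar f$ always exists. The curvature of $h$ tends to $-1$ at infinity, so $\sec_h\le-\kappa_0^2$ for some $\kappa_0>0$.

Take the solution of \eqref{eq} that is invariant under the action of $O(2)$ on $\theta$. It has the form $F(\theta,p)=(\theta,\bar F(p))$. So $\partial_\theta$ is a singular direction of $dF$, with singular value $\mu_\theta=V_0(\bar F)/V$.

\begin{lemma}\label{L:unif}
There is a constant $C$, independent of $\delta,\epsilon\in(0,1]$, such that $\sup u+\|u\|_{L^2}\le C$ and $1/C\le\mu_\theta\le C$.
\end{lemma}
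\begin{proof}
Mark the quantities belonging to $f$ with the letter $f$. By \eqref{jac} and von Neumann's trace inequality,
\[
\ip T{\nabla\xi_1}-\ip{T_f}{\nabla\xi}\ge\sum_i(\tau_i-\tau_i^f)(\mu_i-\mu_i^f)+\ip{T_f}{(H_0-1)\,df}.
\]
The sum is nonnegative. We have $H_0\ge\kappa_0u\coth(\kappa_0u)$ on $\xi^\perp$. Outside a compact set $K_1$ the map $df$ is close to an isometry, so there the last term is at least $c\min\{u,u^2\}$, and $|\Div T_f|\le Cr^{-q}$ uniformly in $\delta$. By \eqref{pen}, we also have $\ip T{\nabla\xi_1}\ge\mu_\theta-C$ everywhere.

Let $0<\zeta\le1$ be smooth, equal to $1$ on $K_1$ and to $r^{-A}$ near infinity. The vector field $T^*\xi_1-(1-\zeta)T_f^*\xi$ and its divergence are integrable, so the divergence has integral zero. Using \eqref{eq} and the two lower bounds, we get
\begin{equation}\label{coer}
\int\zeta(\mu_\theta-C)+c\int(1-\zeta)\min\{u,u^2\}\le C\int(\zeta+r^{-q})\,u .
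\end{equation}

Here $r^{-q}$ is extended to a bounded function on $P$. Outside a large compact set,
\[
Cr^{-q}u\le\tfrac c2(1-\zeta)\min\{u,u^2\}+C'r^{-2q},
\]
and $r^{-2q}$ is integrable. On that compact set, $r^{-q}\le C\zeta$. Next, $\log V_0$ differs from the distance to a fixed point of $M_0$ by a bounded amount, so $u\le\log\mu_\theta+2|\log V|+C$. Therefore any fixed multiple of $u$ is at most $\frac12\mu_\theta+C'(1+|\log V|)$, and $\zeta|\log V|$ is integrable.

So the right side of \eqref{coer} can be absorbed, and we find $\int\zeta\mu_\theta+\int\min\{u,u^2\}\le C$. Proposition~\ref{P:ex}(1) now bounds $\sup u$, and the $L^2$ bound follows. Finally, $\nabla\log V_0$ is bounded and $V$ is comparable to $V_0\circ\bar f$, which gives the bounds on $\mu_\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(2)]
Suppose that $m(g,V_0)=0$. By part (1), $\hat g$ is Einstein. Consider a maximum point of $y$. By \eqref{max1} and \eqref{pen}, $\K\le C$ there. On the other hand,
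\[
\K\ge2\kappa_0^2\,\bar\mu_\theta\bar\mu_j-C
\]
for each singular value $\mu_j$ other than the one in the circle direction. By Lemma~\ref{L:unif},
\begin{equation}\label{muC}
\mu_1\le C\quad\text{at any maximum point of }y,
\end{equation}
with $C$ independent of $\delta$ and $\epsilon$.

Fix $\delta$. As in Step 2 of the proof of Proposition~\ref{P:ex}, \eqref{muC} bounds $dF$ independently of $\epsilon$. By Lemma~\ref{L:unif} and Proposition~\ref{P:ex}(2), we may let $\epsilon\to0$ along a subsequence. The limit is an invariant solution $\xi\in H^\infty$ of $\Div T=0$. The bounds on $\mu_\theta$ persist, so \eqref{muC} holds for it by the same argument.

We claim that $y\le y_*$ if $\delta$ was chosen small enough. Otherwise, since $y\to y_*$ at infinity, $y$ attains a maximum larger than $y_*$. At that point, \eqref{muC} and \eqref{yJ} confine all $\mu_i$ to a compact subinterval of $(0,\infty)$ that does not depend on $\delta$. Lemma~\ref{L:conv} gives $\K\ge y-y_*>0$, while \eqref{max1} gives $\K\le0$. This proves the claim.

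By \eqref{yJ}, $J\le1$, with equality only where $dF$ is an isometry. Lemma~\ref{L:flux} with $\M=0$ and Fatou's lemma give $J\equiv1$. So $\bar F:M\to M_0$ is a local isometry of complete manifolds, hence a covering map. Since $M_0$ is simply connected, $\bar F$ is an isometry.
\end{proof}

Corollary~\ref{C2} follows from Theorem~\ref{T1} and Example~\ref{ex1}.

\section{Static black holes and the Penrose inequality}

To lift a competitor in Theorem~\ref{T3} without a cone angle, we need both $V=0$ and $|\nabla V|=\kappa$ on its inner boundary. These conditions are overdetermined on $\partial M$, so we let the boundary move.

We use the regularity theory of the one-phase problem. On a smooth Riemannian manifold of dimension $n\le4$, let $V\ge0$ be a local minimizer of
\[
\int|\nabla V|^2+nV^2+\kappa^2\mathbf 1_{\{V>0\}}.
\]
Then the following hold.
\begin{enumerate}
\item[(a)] If $V(p)=0$, then $V\le C$ on $B_1(p)$. If $V\le1/C$ on $B_1(p)$, then $V$ vanishes near $p$. The constant is uniform under bounded geometry.
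\item[(b)] The set $\Omega=\{V>0\}$ has smooth boundary. The function $V$ is smooth on $\overline\Omega$, with $\Delta V=nV$ in $\Omega$ and $|\nabla V|=\kappa$ on $\partial\Omega$.
\end{enumerate}
These facts go back to Alt--Caffarelli \cite{AC}. For (b), blow-ups are Euclidean minimizing cones \cite{We}, and these are flat when $n\le4$ \cite{CJK,JS}. Flat free boundaries are $C^{1,\alpha}$ for equations with variable coefficients and a right-hand side \cite{DS}, and they are then smooth \cite{KN}.

\begin{proof}[Proof of Theorem~\ref{T3}]
\noindent{\bf Step 1: doubling.}
Let $M'$ be the double of $M$ along $\partial M$. Since $H\le0$, Miao's mollification \cite{Mi} gives smooth metrics $g_j$ on $M'$ with these properties. They converge uniformly to the doubled metric, they agree with it outside collars $U_j$ that shrink to $\partial M$, and $R_{g_j}\ge-C$.

Let $\Omega\subset M'$ be a domain with compact boundary that contains the original end and omits the other. The points of $M$ that lie in $\Omega$, and whose reflections do not, form an exterior region in $M$. Its boundary area is at most that of $\Omega$ in the doubled metric. Hence
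\begin{equation}\label{area}
|\partial\Omega|_{g_j}\ge(1-o(1))\,\mathcal A(M,g).
\end{equation}

\noindent{\bf Step 2: the free boundary.}
Let $V_1>0$ solve $\Delta_{g_j}V_1=nV_1$, with $V_1-V_0=O(r^{1-q})$ on the original end and $V_1\to0$ on the other. On the second end $V_1$ decays at every rate less than $n$, so it lies in $H^1$ there. By the maximum principle, $V_1$ is bounded near $\partial M$ uniformly in $j$.

Over $z\in H^1(M')$ with $V:=V_1-z\ge0$, minimize
\[
\int_{M'}|\nabla z|^2+nz^2+\kappa^2\big(\mathbf 1_{\{V>0\}}-\mathbf 1_M\big).
\]
The functional is finite for some $z$. Outside a compact subset of $M$ we have $nV_1^2\ge2\kappa^2$, so there the integrand is at least $|\nabla z|^2+\frac n2z^2$. The direct method and Fatou's lemma therefore give a minimizer, and truncation shows that $V\le V_1$. Because $V_1$ solves the linear equation, $V$ is a local minimizer of the one-phase functional.

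By (a), $V$ vanishes far out in the second end. Also $V>0$ far out in the original end, since otherwise $z\ge V_1-C$ on a divergent sequence of unit balls, contradicting $z\in L^2$. Near infinity in that end, $z$ is an $H^1$ solution of $\Delta z=nz$, so it decays at every rate less than $n$. Thus $V$ and $\Omega=\{V>0\}$ satisfy the hypotheses of Lemma~\ref{L:mass}, and \eqref{area} applies. By the maximum principle $\Omega$ has no bounded component, so it is connected.

\medskip\noindent{\bf Step 3: the lift.}
Form $P$ from $(\mathbb R/\ell\mathbb Z)\times\overline\Omega$, with $\ell=2\pi/\kappa$, by collapsing the circles over $\partial\Omega$. Put $\hat g=V^2d\theta^2+g_j$. The map $M\to N$ extends to $M'$ by reflection. Combine it with a function $\overline\Omega\to[0,\infty)$ that vanishes on $\partial\Omega$ and equals the first coordinate of $M_0$ near infinity. This gives a continuous map $P\to P_0=\mathbb R^2\times N$ extending the identification of the ends.

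In Fermi coordinates along $\partial\Omega$ we have $V=\kappa s+O(s^2)$. So $\hat g$ is a Lipschitz metric on $P$, smooth away from the codimension two submanifold $\partial\Omega$. In coordinates, its scalar curvature is the divergence of a bounded vector field plus a bounded function. A bounded field has no flux through a set of codimension two, so the distributional scalar curvature is the bounded function $R_{g_j}-2n$.

Mollify $\hat g$ near $\partial\Omega$ in the two normal variables. For Lipschitz metrics the commutator between mollification and scalar curvature is bounded. So the mollified metrics have uniformly bounded scalar curvature, which converges pointwise off $\partial\Omega$. By dominated convergence, Theorem~\ref{T4} holds for $\hat g$.

We have $\rho_{\hat g}\le1$ except over $U_j$, where $\rho_{\hat g}\le C$ and $V\le C$. Hence Lemma~\ref{L:mass} gives
\[
m(g,V_0)-2\kappa\big(|\partial\Omega|_{g_j}-|\partial M_0|\big)\ge-C\Vol(U_j).
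\]
Now use \eqref{area} and let $j\to\infty$.

Finally, the horizon $\partial M_0$ is totally geodesic and $\sec_b\le0$. So the normal projection onto it does not increase distances, and $\mathcal A(M_0,b)=|\partial M_0|$. Thus the background attains equality.
\end{proof}

\appendix
\section{Proof of the divergence identity}\label{app}

We prove Proposition~\ref{P:id}. The calculation is pointwise, and its notation is local to this appendix.

\subsection*{The frame}
The map $U=(W^{-1},X):TP\to TP\oplus F^*TP_0$ is an isometric embedding, and $UW=(I,G)$. At the given point, the vectors
\[
U_i=(c_ie_i,x_if_i),\qquad N_\alpha=(-x_\alpha e_\alpha,c_\alpha f_\alpha)
\]
form an orthonormal basis. Write
\[
(\nabla_kU)e_i=\sum_j\omega_{kij}U_j+\sum_\alpha\sigma_{ki\alpha}N_\alpha,\qquad B^\alpha_{ki}=\ip{(\nabla_kG)e_i}{f_\alpha}.
\]
Then $\omega_{kij}=-\omega_{kji}$ and $B^\alpha_{ki}=B^\alpha_{ik}$. Differentiating $UW=(I,G)$ and using the symmetry of $\nabla_kW$ gives
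\begin{equation}\label{A1}
\sigma_{ki\alpha}=c_ic_\alpha B^\alpha_{ki},\qquad(w_i+w_j)\,\omega_{kij}=x_jB^j_{ki}-x_iB^i_{kj},\qquad(\nabla_kW)_{ii}=x_iB^i_{ki}.
\end{equation}

Put $Z=-U^*\Div U$. Since $U^*U=I$,
\[
2\ip Z{e_k}=\sum_j\big(\ip{U_j}{(\nabla_jU)e_k}-\ip{U_k}{(\nabla_jU)e_j}\big).
\]
Take the divergence. The second derivatives of $U$ occur only as a commutator, which equals
\[
\sum_{i\ne j}\big[\sec_g(e_i,e_j)-c_ic_j\sec_g(e_i,e_j)-\bar\mu_i\bar\mu_j\sec_h(f_i,f_j)\big]=\K .
\]
Therefore
\begin{equation}\label{A2}
2\Div Z=Q-|\Div U|^2+\K,\qquad Q:=\sum\sigma_{ki\alpha}\sigma_{ik\alpha}+\sum\omega_{kij}\omega_{ikj}.
\end{equation}

\subsection*{Positivity of $Q$}
The first sum is $\sum c_ic_kc_\alpha^2(B^\alpha_{ki})^2$. The second consists of $\sum\omega_{iij}^2$ and of terms with three distinct indices. For the indices $1,2,3$, put $z_1=x_1B^1_{23}$, $z_2=x_2B^2_{13}$ and $z_3=x_3B^3_{12}$. By \eqref{A1}, these terms add up to
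\[
-2(\omega_{123}\omega_{231}+\omega_{231}\omega_{312}+\omega_{312}\omega_{123})
=2\,\frac{w_1(z_2-z_3)^2+w_2(z_3-z_1)^2+w_3(z_1-z_2)^2}{(w_1+w_2)(w_2+w_3)(w_3+w_1)}\ge0 .
\]
Hence $Q\ge(\min c_i)^4|\nabla G|^2$, and also $Q\ge\sum_\alpha Q_\alpha$, where
\[
Q_\alpha=\sum_i(\sigma_{ii\alpha}^2+\omega_{ii\alpha}^2)+2c_\alpha\sum_{i\ne\alpha}c_i^3(B^i_{i\alpha})^2 .
\]

\subsection*{The identity}
Fix $\alpha$, and abbreviate $c=c_\alpha$, $x=x_\alpha$, $\tau=\tau_\alpha$, $\sigma_i=\sigma_{ii\alpha}$, $\omega_i=\omega_{ii\alpha}$. Put $s_i=\tau_i^2$ and $s=\tau^2$. Then $c_i=\frac{1-s_i}{1+s_i}$, $x_i=\frac{2\tau_i}{1+s_i}$, and $c+\tau x=1$. Define
\[
a_i=\sigma_i+\tau\omega_i,\qquad a_i'=\omega_i-\tau\sigma_i,\qquad\beta_i=-(1-s)c_i\tau_iB^i_{i\alpha}.
\]
By \eqref{A1}, $(c_i+c)\omega_i=x\sigma_i-cc_ix_iB^i_{i\alpha}$. This rearranges to
\begin{equation}\label{A3}
\beta_i=a_i'-\tau s_ia_i=(1+s)\omega_i-\tau(1+s_i)a_i .
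\end{equation}

From $X=T(1+W^{-1})$ we get $(\nabla T)(1+W^{-1})=\nabla X-T\nabla W^{-1}$. We also have $(-\tau e_\alpha,f_\alpha)=N_\alpha+\tau U_\alpha$. These two facts give the first formula below, and the last formula of \eqref{A1} gives the second:
\begin{equation}\label{A4}
\Psi_\alpha=\tfrac12\sum_i(1+s_i)a_i,\qquad\sum_i\beta_i=-(1+s)\,c\,\partial_\alpha y .
\end{equation}

Let $\Omega_\alpha=\sum_i\omega_i$ and $S_\alpha=\sum_i\sigma_i$, so that $\Div U=\sum_\alpha(\Omega_\alpha U_\alpha+S_\alpha N_\alpha)$. Summing \eqref{A3} over $i$ yields $\Omega_\alpha=x\Psi_\alpha-c\,\partial_\alpha y$. In other words,
\[
W^{-1}\nabla y=Z+X^*\Psi .
\]
Define $D_\alpha=S_\alpha-c\Psi_\alpha$. Since $(\Div X)_\alpha=cS_\alpha+x\Omega_\alpha$, we have
\[
-|\Div U|^2+2\ip{\Div X}\Psi=|\Psi|^2-|D|^2-|W^{-1}\nabla y|^2 .
\]
Together with \eqref{A2}, this proves \eqref{id}. Moreover, $S_\alpha=\sum a_i-\tau\Omega_\alpha$, so
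\begin{gather}
D_\alpha=\sum_ia_i-\Psi_\alpha+\tau c\,\partial_\alpha y=\sum_i\frac{c_i}{1+c_i}\,a_i+\tau c\,\partial_\alpha y,\label{A5}\\
(\Div W^{-1})_\alpha=-xS_\alpha+c\,\Omega_\alpha=-xD_\alpha-c^2\partial_\alpha y .\notag
\end{gather}
As $\sum a_i^2\le2Q_\alpha$, these formulas prove \eqref{D2}.

\subsection*{The estimate \eqref{D1}}
By \eqref{A4} and \eqref{A5}, $D_\alpha$ differs by $O(|\Psi|+|\nabla y|)$ from
\[
\Xi=\sum_ia_i-\tfrac7{10}\sum_i(1+s_i)a_i-\tfrac\tau5\sum_i\beta_i .
\]
It suffices to show that $\Xi^2\le\frac{92}{100}Q_\alpha$.

For $i=\alpha$ we have $\omega_\alpha=0$ and $\beta_\alpha=-\tau(1+s)a_\alpha$. For $i\ne\alpha$, write $\beta_i=s_i(a_i'-\tau s_ia_i)+(1-s_i)\beta_i$. With $v(\lambda)=3-7\lambda+2s\lambda^2$, we obtain
\[
10\,\Xi=(1-s)(3-2s)a_\alpha+\sum_{i\ne\alpha}\big[v(s_i)a_i-2\tau s_ia_i'-2\tau(1-s_i)\beta_i\big].
\]
Put $\gamma_i^2=2(1-s)c_i^3(B^i_{i\alpha})^2$. Then
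\begin{gather*}
(1+s)Q_\alpha=(1+s)a_\alpha^2+\sum_{i\ne\alpha}(a_i^2+a_i'^2+\gamma_i^2),\\
(1-s_i)^2\beta_i^2=\tfrac12(1-s)s_i(1-s_i^2)\gamma_i^2\le s_i(1-s_i)\gamma_i^2 .
\end{gather*}
By Cauchy--Schwarz,
\begin{equation}\label{A6}
100\,\Xi^2\le Q_\alpha\Big[9(1-s)^2+\sum_{i\ne\alpha}(1+s)\big(v(s_i)^2+4ss_i\big)\Big].
\end{equation}

The function $v$ is decreasing on $[0,1]$. We distinguish two cases.
\begin{itemize}
\item If $v(s_i)\ge0$, then $v(s_i)\le3-5s_i$. So $v(s_i)^2+4ss_i\le9$, and the summand in \eqref{A6} is at most $9(1+s)$.
\item If $v(s_i)\le0$, then $|v(s_i)|\le4-2s$. So the summand is at most
\[
4(1+s)\big((2-s)^2+s\big)=16+4s(1-s)^2<16.6 .
\]
\end{itemize}
Since $d\le6$, there are at most five summands. The bracket in \eqref{A6} is therefore at most
\[
\max\{9(1-s)^2+45(1+s),\ 9+83\}\le92 .
\]
This completes the proof. \qed

\end{document}
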